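# Inference with an Inconsistent Bootstrap

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that percentile bootstrap intervals remain valid in a large class of problems where the bootstrap is inconsistent. The reason is isoperimetric. On the normal quantile scale, the bootstrap $p$-value of the true parameter is asymptotically no more dispersed than a standard normal variable, so undercoverage can only come from bias. For half-sampling we prove this for arbitrary estimators based on independent data, assuming only that a single observation is unlikely to decide the sign of the estimation error. No limit distribution, rate of convergence or differentiability is needed. If the estimator is asymptotically median unbiased, the range of 39 half-sample estimates has asymptotic coverage at least 95%, and the nominal 95% percentile interval has asymptotic coverage above 94.9999%. The latter interval is equivalent to the Wald interval in regular problems. For Efron's bootstrap, the same bounds hold whenever the limit is a measurable function of a Gaussian element, and a symmetry condition gives at least nominal coverage at every level. This covers the maximum score estimator and establishes an overcoverage phenomenon previously observed in simulations. As an application, we obtain intervals for smooth functionals that need no tuning sequence and are uniformly valid under first order degeneracy.

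**Keywords:** Bootstrap failure, Percentile interval, First order degeneracy, Median bias, Gaussian isoperimetry, Cube root asymptotics.

**JEL Classification:** C12, C14, C15

## 1 Introduction

Bootstrap inference on a scalar parameter $\beta$ is usually justified by consistency: the conditional law of $\hat\beta_n^*-\hat\beta_n$ must approach the law of $\hat\beta_n-\beta$. This property is fragile. For plug-in estimators $\phi(\hat\theta_n)$, it fails when $\phi$ is only directionally differentiable (Fang and Santos, 2019) and when the first derivative of $\phi$ vanishes (Chen and Fang, 2019). It also fails for the maximum score and Grenander estimators (Abrevaya and Huang, 2005; Sen, Banerjee and Woodroofe, 2010). The usual response is to design a new resampling scheme for the irregularity at hand, which typically requires a rate of convergence and a tuning sequence.

What a practitioner needs, however, is coverage. Efron's percentile interval runs between two quantiles of $\hat\beta_n^*$ itself. Ignoring ties, it covers $\beta$ when the bootstrap $p$-value
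$$
U_n=P_W(\hat\beta_n^*<\beta)
$$
is not too close to zero or one, where $P_W$ is probability given the data. In regular problems $U_n$ is asymptotically uniform. In irregular problems its limit depends on the estimator in a complicated way. We show that the possible limits nevertheless obey one common constraint:
$$
\Phi^{-1}(U_n)\xrightarrow{L}T(Z),\qquad Z\sim N(0,1),\quad T\text{ nondecreasing and 1-Lipschitz}.\tag{1}
$$
Irregularity can therefore shift the $p$-value or concentrate it, but cannot spread it out.

Our first contribution is to prove (1), along subsequences, for half-sampling applied to an arbitrary estimator. The observations need only be independent. The one condition on the estimator is that, with probability tending to one, no single deletion moves it across $\beta$. The proof rests on a version of Bobkov's isoperimetric inequality for general product spaces, in which the gradient is replaced by leave-one-out differences.

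Our second contribution turns (1) into coverage guarantees that depend on one number, the median bias. For the range of $B$ bootstrap replicates, the least favorable estimator with a given median bias is a normal one. For the percentile interval this is very nearly so. Both intervals shrink at the rate of the estimator, which need not be known.

Our third contribution is to prove (1) for Efron's bootstrap, and other schemes, whenever the replicates converge to a measurable function of a Gaussian element. This includes the framework of Chen and Fang (2019) with a Gaussian limit, as well as cube root asymptotics. If the limit has a sign symmetry, the percentile interval has at least its nominal coverage at every level. Léger and MacGibbon (2006) found overcoverage by simulation for Chernoff's estimator of the mode, and Chakraborty and Ghosal (2021) found it numerically for credible intervals in monotone regression. Our result explains both findings.

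Finally, we return to functionals that may be first order degenerate. Chen and Fang (2019, Appendix A) handle unknown degeneracy by a pretest, and leave the local properties of the resulting confidence regions open. For twice continuously differentiable functions of a Euclidean parameter, we show that the percentile interval of a jackknifed plug-in estimator is valid at every fixed point. It is uniformly valid after a fixed adjustment of the level that does not depend on the functional or the dimension.

Two earlier results are closest to ours. Hartigan (1969) showed that random subsamples give exact intervals for the center of a symmetric distribution, for means and related estimators. Kuchibhotla, Balakrishnan and Wasserman (2024) showed that median unbiasedness alone validates the range of estimates from disjoint batches. Their interval, the HulC, does not need our deletion condition, but it is not asymptotically equivalent to the Wald interval in regular problems. We obtain that equivalence, and show by example that the deletion condition cannot be dropped for our intervals. Cavaliere and Georgiev (2020) give conditions under which the $p$-value is uniform although the bootstrap limit is random; our $p$-values are generally not uniform. Subsampling (Politis and Romano, 1994), the numerical delta method (Hong and Li, 2018) and the reshaped bootstrap (Cattaneo, Jansson and Nagasawa, 2020) restore consistency through tuning sequences. Bei and Navjeevan (2026) obtain uniformly valid intervals under degeneracy by inverting minimum distance tests.

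The probabilistic ideas have a long history. The Lipschitz property of Gaussian smoothing on the quantile scale is in Bakry and Ledoux (1996), and our Lemma A.2 is a biased-coin form of a level one inequality of Khot, Kindler, Mossel and O'Donnell (2007). Lemma A.3 adapts the induction of Bobkov (1997) and the martingale argument of Barthe and Maurey (2000). Theorem 3.2(i) is a relative of the noise stability theorems of Borell (1985) and Mossel, O'Donnell and Oleszkiewicz (2010). To our knowledge, these ideas have not been used to establish bootstrap coverage.

Throughout, $Z$ is standard normal with cdf $\Phi$, and $I(u)\equiv\Phi'(\Phi^{-1}(u))$ with $I(0)=I(1)=0$. We write $\|\cdot\|$ for the Euclidean norm and $\|\cdot\|_\infty$ for the maximum norm.

Section 2 gives the setup and examples. Section 3 contains the main results, Section 4 treats smooth functionals, and Section 5 concludes. Proofs are in the appendices.

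## 2 Setup and Background

### 2.1 General Setup

The data are $X=(X_1,\dots,X_n)$ and the target is $\beta_n\in\mathbf R$. The sample spaces, the distribution and the estimator may all change with $n$. Our results therefore hold uniformly over any class on which their assumptions hold uniformly.

A replicate $\hat\beta_n^*$ is a real-valued measurable function of $X$ and of weights $W$ independent of $X$. Allowing for ties, define the $p$-value and the median bias by
$$
U_n\equiv P_W(\hat\beta_n^*<\beta_n)+\tfrac12P_W(\hat\beta_n^*=\beta_n),\qquad \Delta_n\equiv|E[U_n]-\tfrac12|.
$$

We study two intervals. Let $\hat c_a\equiv\inf\{c:P_W(\hat\beta_n^*\le c)\ge a\}$. For $\alpha\in(0,\frac12)$, the *percentile interval* of nominal level $1-2\alpha$ is $C_n(\alpha)\equiv[\hat c_\alpha,\hat c_{1-\alpha}]$. The *range interval* $R_n(B)$ runs from the smallest to the largest of $B$ conditionally independent replicates. The definitions give
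$$
\alpha<U_n<1-\alpha\ \Longrightarrow\ \beta_n\in C_n(\alpha),\qquad P_W(\beta_n\notin R_n(B))\le U_n^B+(1-U_n)^B.\tag{2}
$$

By *half-sampling* we mean that each observation is kept independently with probability $1/2$, and the estimator is recomputed on those kept. With i.i.d. data, a replicate is then the estimator evaluated on a genuine sample of binomial size. In that case $\Delta_n$ is a property of the estimator and can be studied without any bootstrap theory.

### 2.2 Related Examples

**Example 2.1 (Determinants).** To test whether a square matrix $\Pi$ is singular, one may check whether an interval for $\beta=\det\Pi$ contains zero. The derivative of the determinant vanishes when the rank of $\Pi$ is deficient by two or more. The rate of convergence and the limit law thus vary over the null hypothesis. ∎

**Example 2.2 (Cube Root Asymptotics).** Let $\hat\vartheta_n$ maximize $\sum_i m(X_i,\vartheta)$ for a bounded function $m$, and let $\beta=a^\intercal\vartheta_0$. Under the conditions of Kim and Pollard (1990, Theorem 1.1),
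$$
n^{1/3}(\hat\vartheta_n-\vartheta_0)\xrightarrow{L}\arg\max_s\{\mathbb G(s)-\tfrac12s^\intercal Vs\}\tag{3}
$$
for a centered Gaussian process $\mathbb G$ with $\mathbb G(0)=0$. For the maximum score estimator and Chernoff's estimator of the mode, $\mathbb G$ has stationary increments. ∎

**Example 2.3 (Monotone Regression).** Chakraborty and Ghosal (2021) study projection-posterior intervals for a monotone regression function at a point. At credibility $1-2\alpha$ the limiting coverage is $P(\alpha\le U\le1-\alpha)$, where
$$
U=P\big(\arg\min_t\{\mathbb B_0(t)+\mathbb B_1(t)+t^2\}\ge0\,\big|\,\mathbb B_0\big)
$$
and $\mathbb B_0,\mathbb B_1$ are independent two-sided Brownian motions. ∎

### 2.3 Contractions of the Uniform Law

**Definition 2.1.** For $\kappa>0$, the class $\mathcal C_\kappa$ consists of the point masses at $0$ and $1$, together with the laws of $\Phi(T(Z))$ for nondecreasing $\kappa$-Lipschitz functions $T:\mathbf R\to\mathbf R$.

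The uniform law belongs to $\mathcal C_1$, with $T(y)=y$. An asymptotically linear estimator with a bias of the order of its standard error has $T(y)=y+b$. The point masses describe estimators whose errors always have the same sign.

## 3 The Bootstrap

### 3.1 Arbitrary Estimators

We begin with a result that uses no asymptotic theory for the estimator.

**Assumption 3.1.** (i) $X_1,\dots,X_n$ are independent; (ii) $W_1,\dots,W_n$ are i.i.d., with $P(W_i=0)=\rho$ for a fixed $\rho\in(0,1)$; (iii) $\hat\beta_n^*$ does not depend on $X_i$ when $W_i=0$.

Let $\hat\beta^*_{n,-i}$ be the replicate recomputed with $W_i$ set to zero.

**Assumption 3.2.** $\pi_n\equiv P\big(\operatorname{sgn}(\hat\beta^*_{n,-i}-\beta_n)\ne\operatorname{sgn}(\hat\beta_n^*-\beta_n)\text{ for some }i\le n\big)\to0$.

Assumption 3.1 holds with $\rho=1/2$ for half-sampling. The $X_i$ may be clusters, and they may have any dimension and different distributions. Assumption 3.2 says that a pivotal observation is unlikely. It places no restriction on the combined effect of many observations.

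**Theorem 3.1.** *Under Assumptions 3.1 and 3.2, every subsequential limit law of $U_n$ belongs to $\mathcal C_\kappa$ with $\kappa=\sqrt{(1-\rho)/\rho}$. In particular, under half-sampling it belongs to $\mathcal C_1$.*

The idea is as follows. Deleting $X_i$ has the same effect on $U_n$ as conditioning on $W_i=0$. The leave-one-out changes in $U_n$ are therefore covariances between a $[0,1]$-valued function and independent coin flips. The Neyman–Pearson lemma and the central limit theorem bound their Euclidean norm by about $\kappa I(U_n)$. Thus $\Phi^{-1}(U_n)$ has a leave-one-out gradient of norm at most about $\kappa$, whatever the estimator. Isoperimetry converts this bound into a statement about its law.

The next proposition gives two ways to check Assumption 3.2.

**Proposition 3.1.** *Consider half-sampling from i.i.d. data with a fixed distribution and target $\beta$. Assumption 3.2 holds and $\Delta_n\to0$ in each of the following cases.*

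*(i) For some $s_n>0$, $(\hat\beta_n-\beta)/s_n$ converges to a law giving mass $1/2$ to each open half-line from zero, and $\max_i|\hat\beta_{n,-i}-\hat\beta_n|=o_p(s_n)$, where $\hat\beta_{n,-i}$ omits $X_i$.*

*(ii) $\hat\beta_n=c(\hat\vartheta_n)$, where $\hat\vartheta_n$ maximizes $\sum_i m(X_i,\cdot)$ for a bounded $m$. Moreover, every estimator $\tilde\vartheta_n$ that maximizes this sum up to a bounded amount satisfies $P(c(\tilde\vartheta_n)<\beta)\to\frac12$ and $P(c(\tilde\vartheta_n)\le\beta)\to\frac12$.*

**Remark 3.1.** The constant $\kappa$ is sharp. If $\hat\beta_n^*$ is the unweighted mean of the i.i.d. observations with $W_i\neq0$, and their variance is finite and positive, then $\Phi^{-1}(U_n)\xrightarrow{L}\kappa Z$. For Poisson weights with mean one, $\kappa=\sqrt{e-1}$. Such weights need further structure to reach $\mathcal C_1$, which Section 3.3 provides. ∎

**Remark 3.2.** Assumption 3.2 cannot be dropped. Let the data be uniform on $[0,\beta]$ with $\beta=1$. The estimator $2^{1/n}\max_iX_i$ is exactly median unbiased. Fix $c>2\log2$. On the event $\max_iX_i<1-c/n$, whose probability tends to $e^{-c}$, a half-sample replicate is below $1$ with conditional probability tending to one. Both intervals therefore have limiting coverage at most $3/4$, for every $\alpha$ and $B$. ∎

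### 3.2 Coverage and Length

Membership in $\mathcal C_1$ leaves only the location of the $p$-value unrestricted, and the median bias controls that location.

**Theorem 3.2.** *Suppose that every subsequential limit law of $U_n$ belongs to $\mathcal C_1$, and that $\limsup_n\Delta_n\le\Delta<\frac12$.*

*(i) With $b_0\equiv\sqrt2\,\Phi^{-1}(\frac12+\Delta)$, for every $B\ge2$,*
$$
\liminf_{n\to\infty}P(\beta_n\in R_n(B))\ge1-E\big[\Phi(Z+b_0)^B+\Phi(-Z-b_0)^B\big].
$$
*When $\Delta=0$, the right side equals $1-2/(B+1)$.*

*(ii) Let $\alpha<\frac12-\Delta$ and $z\equiv\Phi^{-1}(1-\alpha)$, and let $b$ solve $E[\Phi(\min\{Z+b,z\})]=\frac12+\Delta$. Then*
$$
\liminf_{n\to\infty}P(\beta_n\in C_n(\alpha))\ge\Phi(z-b)-\Phi(-z-b).
$$

*(iii) The inequalities $\limsup_nP(U_n\le\alpha)\le\alpha$ and $\limsup_nP(U_n\ge1-\alpha)\le\alpha$ hold for all $\alpha<\frac12$ if and only if every subsequential limit law of $U_n$ has median $\frac12$. In that case $C_n(\alpha)$ has asymptotic coverage at least $1-2\alpha$ for every $\alpha$.*

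The bound in (i) is attained by a sample mean shifted by $b_0$ standard errors, so it cannot be improved. The bound in (ii) is the coverage for a sample mean shifted by $b$ standard errors, and $b$ is only slightly larger than $b_0$. Indeed,
$$
E[\Phi(\min\{Z+b,z\})]\ge\Phi(b/\sqrt2)-\alpha\Phi(b-z).\tag{4}
$$
Table 1 reports what (4) gives for the nominal 95% interval.

**Table 1: Guaranteed asymptotic coverage of $C_n(0.025)$**

| Median bias $\Delta$ | Upper bound on $b$ | Coverage exceeds |
|---|---|---|
| 0 | 0.0023 | 0.949999 |
| 0.05 | 0.185 | 0.946 |
| 0.10 | 0.365 | 0.934 |

The proofs use $\pi_n\to0$ but never use $n\to\infty$ itself. Hence, for each $B$ and $\epsilon>0$, there is a $\delta>0$ with the following property. For every sample size, every distribution of independent data and every estimator with $\pi_n\le\delta$ and $\Delta_n\le\delta$, the half-sample range interval covers with probability at least $1-2/(B+1)-\epsilon$.

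These guarantees do not come from making the intervals long.

**Proposition 3.2.** *(i) If $\hat\beta_n^*-\beta_n=O_p(s_n)$ unconditionally, then $C_n(\alpha)$ and $R_n(B)$ have length $O_p(s_n)$.*

*(ii) Suppose the data are i.i.d. and $\hat\beta_n-\beta=n^{-1}\sum_i\zeta(X_i)+o_p(n^{-1/2})$, where $\zeta(X_1)$ has mean zero and variance $\sigma^2\in(0,\infty)$. Under half-sampling, the endpoints of $C_n(\alpha)$ are $\hat\beta_n\pm\Phi^{-1}(1-\alpha)\sigma/\sqrt n+o_p(n^{-1/2})$.*

### 3.3 Efron's Bootstrap

In many irregular problems the bootstrap works for an underlying process, and fails only because the estimator is a nonlinear function of that process. We now show that this structure is enough. Let $\hat\beta_n^{*1},\hat\beta_n^{*2},\dots$ be conditionally independent replicates.

**Assumption 3.3.** (i) $\mathbb G_0,\mathbb G_1,\dots$ are i.i.d. centered Gaussian elements of a separable Fréchet space $\mathbb D$, and $\psi:\mathbb D\to\mathbf R$ is Borel measurable with $P(\psi(\mathbb G_0+\mathbb G_1)=0)=0$; (ii) for some $s_n>0$ and every $k$,
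$$
\big((\hat\beta_n^{*j}-\beta_n)/s_n\big)_{j\le k}\xrightarrow{L}\big(\psi(\mathbb G_0+\mathbb G_j)\big)_{j\le k}.
$$

Here $\mathbb G_0$ represents sampling error and $\mathbb G_j$ represents resampling error. In the framework of Chen and Fang (2019), part (ii) follows from their second order Delta method, with $\psi=\phi''_{\theta_0}$ and $s_n=r_n^{-2}$. The data may be dependent and the weights are unrestricted. We do not require $\psi$ to be continuous or homogeneous.

**Theorem 3.3.** *Let Assumption 3.3(i) hold, and put $U\equiv P(\psi(\mathbb G_0+\mathbb G_1)<0\mid\mathbb G_0)$.*

*(i) The law of $U$ belongs to $\mathcal C_1$. If Assumption 3.3(ii) also holds, then $U_n\xrightarrow{L}U$.*

*(ii) Suppose a continuous linear map $J:\mathbb D\to\mathbb D$ preserves the law of $\mathbb G_0$ and satisfies $\psi(Jx)=-\psi(x)$ for almost every value $x$ of $\mathbb G_0+\mathbb G_1$. Then $U$ and $1-U$ have the same law, and $P(\alpha<U<1-\alpha)\ge1-2\alpha$ for every $\alpha<\frac12$.*

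*(iii) $U$ is uniform if and only if $\psi(\mathbb G_0+\mathbb G_1)$ almost surely has the sign of a nondegenerate measurable linear functional of $\mathbb G_0+\mathbb G_1$.*

Part (i) makes Theorem 3.2 available for Efron's bootstrap. Part (ii) gives at least nominal coverage under symmetry. Part (iii) shows that exactness at all levels still requires a form of linearity. None of this conflicts with the known inconsistency theorems, which concern the law of $\hat\beta_n^*-\hat\beta_n$. That law underlies the interval obtained by reflecting $C_n(\alpha)$ about $\hat\beta_n$, for which we make no claim.

#### 3.3.1 Examples Revisited

**Example 2.1 (Continued).** Suppose that $\sqrt n(\hat\Pi_n^{*j}-\Pi_n)$ converges jointly in $j$ to $\mathbb G_0+\mathbb G_j$, where $\operatorname{vec}(\mathbb G_0)$ has a nonsingular Kronecker covariance $\Sigma_2\otimes\Sigma_1$. Appendix B shows that Theorem 3.3(ii) applies along subsequences of any sequence of singular matrices $\Pi_n$. The percentile test of $\det\Pi=0$ thus controls size uniformly, whatever the rank and however weak the nonzero singular values. ∎

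**Example 2.2 (Continued).** Suppose that $\mathbb G$ has stationary increments and that $a^\intercal$ times the limit in (3) has no atom at zero. Then $\mathbb G(-\cdot)$ has the same covariance as $\mathbb G$, so the limit is symmetric. Kim and Pollard's theorem holds for all consistent estimators that maximize the average criterion up to $o_p(n^{-2/3})$. Provided such estimators are consistent, Proposition 3.1(ii) applies, and Theorem 3.2 holds for half-sampling with $\Delta=0$.

Under Efron's bootstrap, the localized criterion converges to the process in (3) with $\mathbb G_0+\mathbb G_j$ in place of $\mathbb G$ (Abrevaya and Huang, 2005; Cattaneo, Jansson and Nagasawa, 2020). Under the conditions of those papers, the argmax continuous mapping theorem gives Assumption 3.3(ii) with $\psi(x)=a^\intercal\arg\max_s\{x(s)-\frac12s^\intercal Vs\}$. Theorem 3.3(ii) applies with $(Jx)(s)=x(-s)$. The ordinary percentile interval for the maximum score estimator is therefore asymptotically valid at every level. ∎

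**Example 2.3 (Continued).** Take $\psi(x)=-\arg\min_t\{x(t)+t^2\}$, and let $J$ be time reversal. Chernoff's distribution is continuous, so Theorem 3.3(ii) applies. The limiting coverage is at least the credibility, at every level. ∎

## 4 Application: Smooth Functionals under Unknown Degeneracy

### 4.1 The Setup

Let $\beta_n=\phi(\theta_n)$, where the gradient of $\phi$ at $\theta_n\in\mathbf R^k$ may be nonzero, zero or local to zero. The plug-in estimator can be severely median biased. For the squared mean at zero its error is always positive, so $\Delta_n=1/2$ and Theorem 3.2 gives nothing. In our framework this bias is the only problem that needs repair.

Split the sample into two halves, with estimators $\hat\theta_1$ and $\hat\theta_2$. We use the two-fold jackknife of Quenouille (1956),
$$
\hat\beta_n\equiv2\phi\Big(\frac{\hat\theta_1+\hat\theta_2}2\Big)-\frac{\phi(\hat\theta_1)+\phi(\hat\theta_2)}2.\tag{5}
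$$
A replicate is obtained by resampling each half separately and recomputing (5).

**Assumption 4.1.** (i) $\phi:\mathbf R^k\to\mathbf R$ is twice continuously differentiable, and $\theta_n$ lies in a compact set on which the gradient and the Hessian never vanish together; (ii) every subsequence has a further subsequence along which $\sqrt n(\hat\theta_a^{*j}-\theta_n)$ converges to $G_{a,0}+G_{a,j}$, jointly over $a\in\{1,2\}$ and finitely many $j$, where the $G_{a,j}$ are i.i.d. centered normal with nonsingular covariance.

Part (ii) holds for sample means under Efron's bootstrap if third moments are uniformly bounded and the covariance matrices are uniformly nonsingular.

### 4.2 A Jackknife Percentile Interval

**Proposition 4.1.** *Let Assumption 4.1 hold.*

*(i) If $\theta_n$ does not depend on $n$, then $\liminf_nP(\beta_n\in C_n(\alpha))\ge1-2\alpha$ for every $\alpha<\frac12$, whether or not the gradient vanishes.*

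*(ii) Along every sequence $\theta_n$, Theorem 3.2 applies with $\Delta=\frac14$. In particular, $\liminf_nP(\beta_n\in C_n(0.0045))>0.95$.*

*(iii) The length of $C_n(\alpha)$ is $O_p(n^{-1/2}\|\nabla\phi(\theta_n)\|+n^{-1})$.*

The procedure needs no derivative estimate, pretest or tuning sequence, and it attains the rate $n^{-1}$ at degenerate points. At regular points, the uniformly valid interval in (ii) is about one third longer than the 95% Delta method interval. This factor is the same for every $\phi$ and $k$. We do not claim that the bound $\Delta=1/4$ is sharp.

## 5 Conclusion

We have shown that coverage of percentile intervals rests on much weaker conditions than bootstrap consistency. For half-sampling, it is enough that the estimator be asymptotically median unbiased and have no pivotal observation. For Efron's bootstrap, a Gaussian limit process can take the place of the second condition. In both cases the regular normal problem is least favorable, exactly for the range interval and almost exactly for the percentile interval. An irregular problem can thus be approached by bounding the median bias of an estimator, without estimating its distribution. We do not provide such bounds for functionals that are second order nondifferentiable, such as the overidentification statistic under partial identification.

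## Appendix A: Proofs of Main Results

We use three published results.

- **Mean central limit theorem** (Goldstein, 2010). If $Y=\sum_iY_i$ is a sum of independent centered variables and has variance one, then $Y$ can be coupled with $Z$ so that $E|Y-Z|\le\sum_iE|Y_i|^3$.
- **Bobkov's inequality** (Bobkov, 1997). For smooth $f:\mathbf R^N\to[0,1]$, we have $I(Ef)\le E\{I(f)^2+\|\nabla f\|^2\}^{1/2}$ under the standard Gaussian measure.
- **Series representation** (Bogachev, 1998, Section 3.5). A centered Gaussian element of a separable Fréchet space has the law of an almost surely convergent series $\sum_lZ_lv_l$, with i.i.d. standard normal $Z_l$ and fixed vectors $v_l$.

We also use an elementary bound. If $0\le h\le1$ is defined on the same space as $Z$, then
$$
E[hZ]\le I(Eh).\tag{A.1}
$$
For $0<Eh<1$, this follows by taking expectations in $h(Z-c)\le(Z-c)_+$ with $c=\Phi^{-1}(1-Eh)$. The other cases are trivial.

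Theorems 3.1 and 3.3 are proved by verifying, for a limit $U$, that
$$
I(E\chi(U))\le E\big\{I(\chi(U))^2+\kappa^2\chi'(U)^2I(U)^2\big\}^{1/2}\quad\text{for all }C^2\text{ maps }\chi:[0,1]\to[0,1].\tag{A.2}
$$
Lemma A.1 shows that this implies membership in $\mathcal C_\kappa$. The three lemmas are stated and proved at the end of this appendix.

**Proof of Theorem 3.1.** Pass to a subsequence along which $U_n\xrightarrow{L}U$. Let
$$
h\equiv1\{\hat\beta_n^*<\beta_n\}+\tfrac121\{\hat\beta_n^*=\beta_n\},
$$
so that $U_n=E_W[h]$. Let $h_i$ be the same quantity with $W_i$ set to zero, and put $U_{n,i}\equiv E_W[h_i]$ and $d_i\equiv U_n-U_{n,i}$. By Assumption 3.1(iii), $U_{n,i}$ does not involve $X_i$. Since $|d_i|\le P_W(h\ne h_j\text{ for some }j)$ for every $i$,
$$
E\|d\|_\infty\le\pi_n.\tag{A.3}
$$
The weights are independent, so $U_{n,i}=E_W[h\,1\{W_i=0\}]/\rho$. Hence $d_i=E_W[h\xi_i]$, where the $\xi_i\equiv1-1\{W_i=0\}/\rho$ are i.i.d. with mean zero and variance $\kappa^2$. Lemma A.2, applied with the data held fixed, gives
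$$
\|d\|\le\kappa,\qquad\|d\|\le\kappa I(U_n)+C\|d\|_\infty^{1/2}.\tag{A.4}
$$

Fix $\epsilon\in(0,\frac12)$ and a $C^2$ map $\chi:[0,1]\to[\epsilon,1-\epsilon]$. Below, $C$ depends only on $\rho$, $\epsilon$ and $\chi$. Put $f\equiv\chi(U_n)$ and $e_i\equiv\chi(U_n)-\chi(U_{n,i})$. Then $|e_i|\le C|d_i|$ and $|e_i-\chi'(U_n)d_i|\le Cd_i^2$. Using (A.3), (A.4) and $\|d\|_\infty\le1$, we obtain
$$
\|e\|\le C,\qquad\sum_iE[e_i^4]\le C\pi_n,\qquad\|e\|\le\kappa|\chi'(U_n)|I(U_n)+C\|d\|_\infty^{1/2}.
$$
Lemma A.3 and Jensen's inequality now yield
$$
I(E\chi(U_n))\le E\big\{I(\chi(U_n))^2+\kappa^2\chi'(U_n)^2I(U_n)^2\big\}^{1/2}+C\pi_n^{1/2}.
$$
The integrands are bounded and continuous in $U_n$, so the inequality in (A.2) holds for this $\chi$. For a general $\chi$, apply this to $\epsilon+(1-2\epsilon)\chi$ and let $\epsilon\downarrow0$. Lemma A.1 completes the proof. ∎

**Proof of Theorem 3.2.** It suffices to argue along a subsequence with $U_n\xrightarrow{L}U$. Then $|EU-\frac12|\le\Delta<\frac12$. We may therefore take $U=\Phi(T(Z))$, with $T$ finite, nondecreasing and 1-Lipschitz.

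(i) Choose $b'$ with $\Phi(b'/\sqrt2)=EU$, so that $|b'|\le b_0$. Put $V\equiv\Phi(Z+b')$, which has the same mean as $U$. The function $T(y)-y-b'$ is continuous and nonincreasing. It has a zero $y_0$, since otherwise the means would differ. With $u_0\equiv\Phi(y_0+b')$, we have
$$
u_0\le U\le V\ \text{ if }Z\ge y_0,\qquad V\le U\le u_0\ \text{ if }Z\le y_0.
$$
Let $F(u)\equiv u^B+(1-u)^B$. By convexity of $F$ and the last display,
$$
E[F(V)]-E[F(U)]\ge E[F'(U)(V-U)]\ge F'(u_0)E[V-U]=0.
$$
The function $F(\Phi(y))$ is even and increasing in $|y|$, and $|Z+b'|$ is stochastically increasing in $|b'|$. Hence $E[F(U)]\le E[F(\Phi(Z+b_0))]$, and the claim follows from (2). When $b_0=0$, $\Phi(Z)$ is uniform and the expectation is $2/(B+1)$.

(ii) The function $\Lambda(t)\equiv E[\Phi(\min\{Z+t,z\})]$ increases continuously and strictly from $0$ to $1-\alpha$, and $\Lambda(0)<\frac12$. Thus $b$ exists, is unique and is positive.

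The set $\{y:|T(y)|<z\}$ is an open interval $(y_-,y_+)$. It is nonempty because $\alpha<EU<1-\alpha$. The Lipschitz property gives $y_+-y_-\ge2z$.

If $y_+<\infty$, then $T(y_+)=z$, and so $T(y)\ge\min\{y+z-y_+,z\}$ for all $y$. Hence $\Lambda(z-y_+)\le EU\le\Lambda(b)$, which gives $y_+-z\ge-b$. The same argument applied to $1-U$ gives $y_-+z\le b$. Both inequalities are trivial for infinite endpoints.

It follows that $[y_-+z,\,y_+-z]$ contains a point $c$ with $|c|\le b$. Therefore
$$
P(\alpha<U<1-\alpha)\ge P(|Z-c|<z)\ge\Phi(z-b)-\Phi(-z-b).
$$
The claim follows from (2) and the portmanteau theorem. Inequality (4) holds because $\Phi(Z+b)-\Phi(\min\{Z+b,z\})\le\alpha1\{Z+b>z\}$.

(iii) The unique median of $U$ is $\Phi(T(0))$. If it equals $\frac12$, then $T(y)$ lies between $0$ and $y$ for all $y$. Hence $P(U\le\alpha)\le\alpha$ and $P(U\ge1-\alpha)\le\alpha$, and the portmanteau theorem gives the stated inequalities. Conversely, those inequalities imply $P(U<\alpha)\le\alpha$ and $P(U>1-\alpha)\le\alpha$. Letting $\alpha\uparrow\frac12$ shows that $\frac12$ is a median. The coverage statement follows from (2). ∎

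**Proof of Theorem 3.3.** (i) Write $\mathbb G_0=\sum_lZ_lv_l$ and $\mathbb G_1=\sum_lZ_l'v_l$, where $\mathbf Z=(Z_l)$ and $\mathbf Z'=(Z_l')$ are independent standard normal sequences. Then $h\equiv1\{\psi(\mathbb G_0+\mathbb G_1)<0\}$ is a measurable function of $\mathbf Z+\mathbf Z'$, and $U=E[h\mid\mathbf Z]$.

Let $h_N$ be the conditional expectation of $h$ given the first $N$ coordinates of $\mathbf Z+\mathbf Z'$, viewed as a function on $\mathbf R^N$. Put $u_N(x)\equiv E[h_N(x+Y)]$ with $Y$ standard normal in $\mathbf R^N$. By martingale convergence,
$$
E|u_N(Z_1,\dots,Z_N)-U|\le E|h_N-h|\to0.
$$
The function $u_N$ is smooth, with $\nabla u_N(x)=E[h_N(x+Y)Y]$. Applying (A.1) in each direction gives $\|\nabla u_N\|\le I(u_N)$. Bobkov's inequality for $\chi(u_N)$ then gives (A.2) for $u_N(Z_1,\dots,Z_N)$ with $\kappa=1$. Let $N\to\infty$ and apply Lemma A.1.

Under Assumption 3.3(ii), conditional independence of the replicates and the absence of an atom at zero give
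$$
E[U_n^k]\to P\big(\psi(\mathbb G_0+\mathbb G_j)<0\text{ for all }j\le k\big)=E[U^k]
$$
for every $k$. The variables are bounded, so $U_n\xrightarrow{L}U$.

(ii) Write $U=u(\mathbb G_0)$. Since $J\mathbb G_1$ has the law of $\mathbb G_1$, almost surely
$$
u(J\mathbb G_0)=P\big(\psi(J\mathbb G_0+J\mathbb G_1)<0\mid\mathbb G_0\big)=1-u(\mathbb G_0).
$$
Since $J\mathbb G_0$ has the law of $\mathbb G_0$, the law of $U$ is symmetric about $\frac12$. Apply Theorem 3.2(iii) to the constant sequence $U$.

(iii) Nondegenerate measurable linear functionals correspond, up to a positive factor, to unit vectors $a\in\ell^2$. If $h=1\{\langle a,\mathbf Z+\mathbf Z'\rangle>0\}$ almost surely, then $U=\Phi(\langle a,\mathbf Z\rangle)$ is uniform.

Conversely, suppose that $g\equiv\Phi^{-1}(U)$ is standard normal. Then $0<u_N<1$, and the functions $g_N\equiv\Phi^{-1}(u_N)$ are 1-Lipschitz. They converge to $g$ in probability, and hence in $L^2$ by Gaussian concentration. Let $Q_l$ be the projection onto Hermite polynomials of degree $l$. We have $\sum_l l\,E[(Q_lg_N)^2]=E\|\nabla g_N\|^2\le1$, so $\sum_l l\,E[(Q_lg)^2]\le1$. Since $g$ has mean zero and variance one, $g=\langle a,\mathbf Z\rangle$ for a unit vector $a$.

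Thus $h$ and $1\{\langle a,\mathbf Z+\mathbf Z'\rangle>0\}$ have the same conditional expectation given $\mathbf Z$. On square integrable functions of $(\mathbf Z+\mathbf Z')/\sqrt2$, this conditional expectation multiplies the Hermite component of degree $l$ by $2^{-l/2}$. It is therefore injective, and the two indicators agree almost surely. ∎

**Proof of Proposition 3.1.** Given the weights, the half-sample is an i.i.d. sample whose size tends to infinity in probability. It therefore suffices to work with a full sample of size $n$.

Let $\beta_n^-$ and $\beta_n^+$ be the smallest and largest of $\hat\beta_n$ and its $n$ leave-one-out versions. A pivotal observation can exist only if $\beta_n^-\le\beta\le\beta_n^+$. This event has probability
$$
P(\beta_n^-\le\beta)-P(\beta_n^+<\beta).
$$
It is enough to show that both terms tend to $\frac12$. That also gives $\Delta_n\to0$, since $\beta_n^-\le\hat\beta_n\le\beta_n^+$.

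In case (i), both $(\beta_n^\pm-\beta)/s_n$ have the same limit as $(\hat\beta_n-\beta)/s_n$. In case (ii), every leave-one-out maximizer maximizes the full criterion up to $2\sup|m|$. Each of $\beta_n^\pm$ is thus of the form $c(\tilde\vartheta_n)$, and the hypothesis applies. ∎

**Proof of Proposition 3.2.** (i) If an endpoint of $C_n(\alpha)$ is farther than $t$ from $\beta_n$, then $P_W(|\hat\beta_n^*-\beta_n|>t)\ge\alpha$. By Markov's inequality, this has probability at most $P(|\hat\beta_n^*-\beta_n|>t)/\alpha$. For $R_n(B)$, use a union bound.

(ii) Let $W_i\in\{0,1\}$ indicate the observations kept. Applying the linear expansion to both samples gives
$$
\sqrt n(\hat\beta_n^*-\hat\beta_n)=n^{-1/2}\sum_i(2W_i-1)\zeta(X_i)+o_p(1).
$$
By Lindeberg's theorem, the conditional law of the right side converges in probability to $N(0,\sigma^2)$. Its quantiles converge accordingly. ∎

**Lemma A.1.** *If a $[0,1]$-valued random variable $U$ satisfies (A.2), then its law belongs to $\mathcal C_\kappa$.*

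*Proof.* We may assume that $U$ is not almost surely $0$ and not almost surely $1$. Put $g\equiv\Phi^{-1}(U)\in[-\infty,\infty]$. For $t\in\mathbf R$ and $s\in(0,\frac12)$, let
$$
\chi(u)\equiv\Phi\Big(\frac{t-\Phi^{-1}(u)}s\Big),\qquad G_s(t)\equiv E\Big[\Phi\Big(\frac{t-g}s\Big)\Big]\in(0,1).
$$
Since $s^{-2}>2$, the first two derivatives of $\chi$ tend to zero at both endpoints. Hence $\chi$ is $C^2$ on $[0,1]$. Moreover,
$$
I(\chi(U))=\Phi'\big((t-g)/s\big),\qquad|\chi'(U)|I(U)=s^{-1}\Phi'\big((t-g)/s\big).
$$
Inequality (A.2) thus reads $I(G_s(t))\le(s^2+\kappa^2)^{1/2}G_s'(t)$, that is,
$$
(\Phi^{-1}\circ G_s)'(t)\ge(s^2+\kappa^2)^{-1/2}.
$$
So $\Phi^{-1}\circ G_s$ is a bijection of $\mathbf R$, which forces $g$ to be finite almost surely. Its inverse $T_s$ is nondecreasing and $(s^2+\kappa^2)^{1/2}$-Lipschitz. Also, $T_s(y)$ is the $\Phi(y)$-quantile of $g+sZ$, with $Z$ independent of $g$.

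Let $T(y)$ be the $\Phi(y)$-quantile of $g$. As $s\downarrow0$, $T_s\to T$ at all continuity points of $T$. The monotone function $T$ is therefore $\kappa$-Lipschitz, and $g$ has the law of $T(Z)$. ∎

**Lemma A.2.** *Let $\xi_1,\dots,\xi_n$ be i.i.d. with mean zero, variance $\kappa^2$ and a finite third moment. Let $h$ be a $[0,1]$-valued random variable, and put $d_i\equiv E[h\xi_i]$. Then $\|d\|\le\kappa$ and*
$$
\|d\|\le\kappa I(Eh)+C\|d\|_\infty^{1/2},
$$
*where $C$ depends only on the law of $\xi_1$.*

*Proof.* Assume $d\ne0$, and put $Y\equiv\sum_id_i\xi_i/(\kappa\|d\|)$. Then $Y$ has variance one and $E[hY]=\|d\|/\kappa$, which gives $\|d\|\le\kappa$. On an extension of the probability space, the mean central limit theorem provides $Z$ with
$$
E|Y-Z|\le C\sum_i|d_i|^3/\|d\|^3\le C\|d\|_\infty/\|d\|.
$$
By (A.1), $\|d\|/\kappa\le I(Eh)+C\|d\|_\infty/\|d\|$. Solving this quadratic inequality in $\|d\|$ gives the claim. ∎

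**Lemma A.3 (Leave-One-Out Isoperimetry).** *Let $X_1,\dots,X_n$ be independent, and let $f$ be a measurable function of them with values in $[\epsilon,1-\epsilon]$, where $\epsilon>0$. For each $i$, let $f_i$ be a measurable function of $(X_j)_{j\ne i}$, and put $e_i\equiv f-f_i$. If $\|e\|\le K$, then*
$$
I(Ef)\le E\big\{I(f)^2+\|e\|^2\big\}^{1/2}+C\Big(\sum_iE[e_i^4]\Big)^{1/2},
$$
*where $C$ depends only on $\epsilon$ and $K$.*

*Proof.* Let $E_k$ denote expectation given $X_1,\dots,X_k$, and define
$$
m_k\equiv E_kf,\qquad v_k\equiv(I(m_k),E_ke_1,\dots,E_ke_k)\in\mathbf R^{k+1},\qquad y_k\equiv\|v_k\|.
$$
Then $y_0=I(Ef)$ and $y_n=\{I(f)^2+\|e\|^2\}^{1/2}$. We show that $y_k$ is a submartingale up to a small error.

Put $\delta_k\equiv m_k-m_{k-1}$ and $c_k\equiv E_ke_k$. Since $f_k$ does not involve $X_k$, independence gives $E_kf_k=E_{k-1}f_k$. Hence $\delta_k=c_k-E_{k-1}c_k$, and so
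$$
E_{k-1}[\delta_k^2]\le E_{k-1}[c_k^2].\tag{A.5}
$$
Write $v_k=(v_{k-1}+w_k,\,c_k)$, where
$$
w_k\equiv\big(I(m_k)-I(m_{k-1}),\,\gamma_k\big),\qquad\gamma_k\equiv(E_ke_i-E_{k-1}e_i)_{i<k}.
$$
Let $a_k\equiv\|v_{k-1}+w_k\|$. Both $a_k$ and $y_{k-1}$ are at least $I(\epsilon)$. Moreover,
$$
|a_k-y_{k-1}|\le\|w_k\|,\qquad a_k\ge y_{k-1}+\langle v_{k-1},w_k\rangle/y_{k-1}.
$$
Since $\sqrt{1+x}\ge1+x/2-x^2/8$ for $x\ge0$, it follows that
$$
y_k\ge a_k+\frac{c_k^2}{2a_k}-\frac{c_k^4}{8a_k^3}\ge y_{k-1}+\frac{\langle v_{k-1},w_k\rangle+c_k^2/2}{y_{k-1}}-C\big(c_k^2\|w_k\|+c_k^4\big).\tag{A.6}
$$

The variables $\delta_k$ and $\gamma_k$ have conditional mean zero. The function $I$ is smooth on $[\epsilon,1-\epsilon]$ and satisfies $II''=-1$. Taylor's theorem therefore gives
$$
E_{k-1}\langle v_{k-1},w_k\rangle=I(m_{k-1})\,E_{k-1}[I(m_k)-I(m_{k-1})]\ge-\tfrac12E_{k-1}[\delta_k^2]-CE_{k-1}|\delta_k|^3.
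$$
By (A.5), the negative quadratic term is offset by the term $c_k^2/2$ in (A.6). Using $\|w_k\|\le C|\delta_k|+\|\gamma_k\|$ and summing over $k$, we obtain
$$
E[y_n]\ge y_0-C\sum_kE\big[|\delta_k|^3+c_k^2|\delta_k|+c_k^2\|\gamma_k\|+c_k^4\big].\tag{A.7}
$$

Let $A\equiv\sum_iE[e_i^4]$, and note that $A\le K^2A^{1/2}$. Jensen's inequality gives $\sum_kE[c_k^4]\le A$ and $\sum_kE[\delta_k^4]\le16A$. Orthogonality of martingale increments gives
$$
\sum_kE[\delta_k^2]\le1,\qquad\sum_kE\|\gamma_k\|^2\le\sum_iE[e_i^2]\le K^2.
$$
By the Cauchy–Schwarz inequality, the sum in (A.7) is at most $CA^{1/2}$. ∎

## Appendix B: Results for Example 2.1 and Section 4

**Example 2.1.** Let $\Pi_n$ be singular, and let $s_n>0$ be the largest absolute coefficient of the polynomial $x\mapsto\det(\Pi_n+x/\sqrt n)$. Along a subsequence, this polynomial divided by $s_n$ converges to a nonzero polynomial $\psi$. The zero set of $\psi$ is Lebesgue null, so Assumption 3.3 holds.

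Choose $v_n$ with $\Pi_nv_n=0$ and $v_n^\intercal\Sigma_2v_n=1$, and put $M_n\equiv\mathrm{Id}-2v_nv_n^\intercal\Sigma_2$. Direct calculation gives
$$
\Pi_nM_n=\Pi_n,\qquad\det M_n=-1,\qquad M_n^\intercal\Sigma_2M_n=\Sigma_2.
$$
Hence $\det(\Pi_n+xM_n/\sqrt n)=-\det(\Pi_n+x/\sqrt n)$, and $\mathbb G_0M_n$ has the law of $\mathbb G_0$. Along a further subsequence $M_n\to M$, and $Jx\equiv xM$ satisfies the condition of Theorem 3.3(ii). ∎

**Proof of Proposition 4.1.** Let $\ell_n$ and $H_n$ be the gradient and Hessian of $\phi$ at $\theta_n$, and put $s_n\equiv n^{-1/2}\|\ell_n\|+n^{-1}$. Evaluate (5) at $\hat\theta_a=\theta_n+x_a/\sqrt n$. Taylor's theorem shows that it differs from $\beta_n$ by
$$
\frac{\ell_n^\intercal(x_1+x_2)}{2\sqrt n}+\frac{x_1^\intercal H_nx_2}{2n}+o(n^{-1}),
$$
uniformly over bounded $(x_1,x_2)$. Part (iii) follows from Proposition 3.2(i).

Pass to a subsequence along which Assumption 4.1(ii) holds and
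$$
\theta_n\to\theta_0,\qquad\ell_n/(2\sqrt n\,s_n)\to\ell,\qquad H_n/(2ns_n)\to H.
$$
If $\ell=0$, then $ns_n\to1$ and $\nabla\phi(\theta_0)=0$, so $H\ne0$ by Assumption 4.1(i). Thus
$$
\psi(x_1,x_2)\equiv\ell^\intercal(x_1+x_2)+x_1^\intercal Hx_2
$$
is a nonzero polynomial. Assumption 3.3 holds with this $\psi$ and with $\mathbb G_j=(G_{1,j},G_{2,j})$.

For (i), a fixed parameter gives either $H=0$ or $\ell=0$. In the first case take $J(x_1,x_2)=(-x_1,-x_2)$, and in the second take $J(x_1,x_2)=(x_1,-x_2)$. Theorems 3.3(ii) and 3.2(iii) then apply.

For (ii), let $Y_a\equiv G_{a,0}+G_{a,1}$. Given $Y_2$, the variable $\psi(Y_1,Y_2)$ is normal, possibly degenerate, with mean $\ell^\intercal Y_2$. This mean is nonpositive with probability at least $\frac12$, and so $P(\psi(Y_1,Y_2)\le0)\ge\frac14$. Likewise $P(\psi(Y_1,Y_2)\ge0)\ge\frac14$. There is no atom at zero, so $\limsup_n\Delta_n\le\frac14$.

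Finally, take $\alpha=0.0045$, for which $z\approx2.612$. At $b=0.96$, the right side of (4) exceeds $0.751$. The constant in Theorem 3.2(ii) is therefore below $0.96$, and the asymptotic coverage is at least
$$
\Phi(z-0.96)-\Phi(-z-0.96)>0.9505.\qquad∎
$$
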